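\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cD}{\mathcal D}
\newcommand{\sD}{\mathsf D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\jm}{\langle m\rangle}

\begin{document}

\title{Homogenization of the oscillating Dirichlet problem:\\ optimal pointwise and $L^p$ estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the optimal convergence rates for elliptic systems with rapidly oscillating periodic Dirichlet data in a smooth, uniformly convex domain $D\subset\R^d$. The coefficients may oscillate on the same scale as the data. With $d(x)$ the distance to the boundary, we prove that
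$$
|u_\e(x)-u_0(x)|\le C\Big(\frac{\e^{(d-1)/2}}{d(x)^{d-1}}+\frac{\e}{d(x)}\Big),
$$
where the second term is absent if the operator does not oscillate. For $d\ge3$ the rate in $L^p$ is $\e^{1/p}$ for all $1\le p<\infty$. For $d=2$ it is $\e^{1/2}$ when $p<2$ and $(\e|\log\e|)^{1/p}$ when $p\ge2$. We also prove that the homogenized boundary data are Lipschitz. Examples show that all these results are sharp.
\end{abstract}

\section{Introduction and main results}

When the Dirichlet data of an elliptic system oscillate on a small scale $\e$, the solution develops a boundary layer. Such layers govern the corrections to homogenized models of periodic materials; see \cite{BLP,Sh} for background. The layer is thin where the boundary cuts across the oscillations and thick where it runs along them. On a curved boundary the second case occurs on a dense set, namely at the points with rational normal. This is the main obstacle to sharp error estimates.

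Let $D\subset\R^d$, $d\ge2$, be a bounded domain with boundary $\Gamma$, and put $d(x)=\operatorname{dist}(x,\Gamma)$. Let $A=(A^{\alpha\beta}_{ij})$, $1\le\alpha,\beta\le d$, $1\le i,j\le N$, be real coefficients on $\R^d$, and let $g(x,\theta)$ take values in $\mathbb C^N$. We consider the problem with a fixed operator,
\begin{equation}\label{F}
\dv(A(x)\nabla u_\e)=0\ \text{ in }D,\qquad u_\e=g(x,x/\e)\ \text{ on }\Gamma,
\end{equation}
and the problem with an oscillating operator,
\begin{equation}\label{O}
\dv(A(x/\e)\nabla u_\e)=0\ \text{ in }D,\qquad u_\e=g(x,x/\e)\ \text{ on }\Gamma.
\end{equation}
For \eqref{F}, the limit $u_0$ solves the same system with data $\int_{\T^d}g(x,\theta)\,d\theta$. For \eqref{O} in a uniformly convex domain, G\'erard-Varet and Masmoudi \cite{GM2} proved that $u_\e$ converges to the solution of
\begin{equation}\label{H}
\dv(\widehat A\nabla u_0)=0\ \text{ in }D,\qquad u_0=g^*\ \text{ on }\Gamma.
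\end{equation}
Here $\widehat A$ is the homogenized tensor, and $g^*(x)$ is determined by a problem in the half-space tangent to $\Gamma$ at $x$.

We recall what is known in smooth, uniformly convex domains. For \eqref{F}, Aleksanyan, Shahgholian and Sj\"olin \cite{ASS1} proved that
\begin{equation}\label{old}
|u_\e(x)-u_0(x)|\le C_\kappa\,\e^{(d-1)/2}d(x)^{-\kappa}\qquad\text{for every }\kappa>d-1.
\end{equation}
In \cite{ASS2} they obtained the $L^p$ rates $\e^{1/2p}$ for $d=2$, $(\e|\log\e|)^{1/p}$ for $d=3$, and $\e^{1/p}$ for $d\ge4$, together with the lower bound $\e^{1/p}$.

For \eqref{O}, the best rates we know of are due to Armstrong, Kuusi, Mourrat and Prange \cite{AKMP} for $d\ge4$, and to Shen and Zhuge \cite{SZ1} for $d=2,3$. For $2\le p<\infty$ and every $\gamma>0$ they read
\begin{equation}\label{oldLp}
\|u_\e-u_0\|_{L^p(D)}\le C_\gamma
\begin{cases}\e^{1/2p-\gamma},&d=2,\\ \e^{1/p-\gamma},&d\ge3.\end{cases}
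\end{equation}
The exponent for $d=2$ has been regarded as optimal \cite{AKMP,Zh}, and the authors of \cite{AKMP} did not expect the loss $\gamma$ to be removable for $C^\infty$ coefficients and data. Shen and Zhuge \cite{SZ2} proved that $g^*\in W^{1,q}(\Gamma)$ for all $q<\infty$; see also \cite{FZ}.

In this paper we reach the endpoint in \eqref{old} and find its sharp form for oscillating operators. We also remove the loss in \eqref{oldLp}, cover the range $1\le p<2$, and double the exponent in \eqref{oldLp} for $d=2$.

\subsection{Assumptions}
The following hypotheses are in force throughout, and $0<\e\le1/2$.
\begin{itemize}
\item[i] (Periodicity) $g(x,\theta)$ is $\Z^d$-periodic in $\theta$. In problem \eqref{O}, $A$ is $\Z^d$-periodic as well.
\item[ii] (Ellipticity) $A^{\alpha\beta}_{ij}\xi^i_\alpha\xi^j_\beta\ge c|\xi|^2$ for some $c>0$ and all $\xi\in\R^{d\times N}$. No symmetry is assumed.
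\item[iii] (Convexity) $D$ is convex and all principal curvatures of $\Gamma$ are positive.
\item[iv] (Smoothness) $\Gamma$, $A$ and $g$ are $C^\infty$, unless stated otherwise.
\end{itemize}

\begin{theorem}[Pointwise estimate]\label{T1}
There is a constant $C$, independent of $\e$ and of $x\in D$, such that the following hold.

{\rm(a)} For problem \eqref{F},
$$
|u_\e(x)-u_0(x)|\le C\,\frac{\e^{(d-1)/2}}{d(x)^{d-1}}.
$$
If $g$ depends only on $\theta$, as in \cite{ASS1}, it suffices that $g\in C^1$.

{\rm(b)} For problem \eqref{O},
$$
|u_\e(x)-u_0(x)|\le C\Big(\frac{\e^{(d-1)/2}}{d(x)^{d-1}}+\frac{\e}{d(x)}\Big).
$$
\end{theorem}

For $d=2,3$ the first term in (b) absorbs the second. The proof gives a finer bound, \eqref{fine} below, which also shows where the error is concentrated. Integrating it yields the next theorem.

\begin{theorem}[$L^p$ estimate]\label{T2}
For both problems \eqref{F} and \eqref{O},
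$$
\|u_\e-u_0\|_{L^p(D)}\le C_p
\begin{cases}
\e^{1/2},&d=2,\ 1\le p<2,\\
(\e|\log\e|)^{1/p},&d=2,\ 2\le p<\infty,\\
\e^{1/p},&d\ge3,\ 1\le p<\infty.
\end{cases}
$$
\end{theorem}

\begin{theorem}[Homogenized data]\label{T3}
The function $g^*$ in \eqref{H} is Lipschitz on $\Gamma$.
\end{theorem}

\begin{theorem}[Optimality]\label{T4}
Let $D$ be the unit ball and $\mathbf e=(0,\dots,0,1)$.

{\rm(a)} Take the Laplacian and $g=e^{2\pi i\theta_d}$, an instance of both \eqref{F} and \eqref{O}. Then
$$
|u_\e(x)-u_0(x)|\ge c\,\frac{\e^{(d-1)/2}}{d(x)^{d-1}}\qquad\text{if }\ |x-\mathbf e|\le2d(x),\quad C\sqrt\e\le d(x)\le c.
$$
For small $\e$ the inequality of Theorem \ref{T2} can be reversed, up to a constant, for every $d$ and $p$.

{\rm(b)} There is a problem \eqref{O} with $N=2$ for which $g^*$ is not differentiable at $\mathbf e$ and, if $d\ge3$,
$$
\liminf_{\e\to0}\ \e^{-1}|u_\e(x)-u_0(x)|\ge\frac{c}{d(x)}\qquad\text{for }x=r\mathbf e,\ 0\le r<1.
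$$
\end{theorem}

\medskip\noindent
{\bf Ideas in the proof:} For \eqref{F} we follow \cite{ASS1,ASS2} and insert the Fourier series of $g$ into the Poisson integral. The gain comes from a partition of $\Gamma$ adapted both to $x$ and to the two stationary points of each mode.

For \eqref{O} we start from the lifted half-space problem of \cite{GM1,GM2}. Its solutions can converge arbitrarily slowly at infinity \cite{Pr}, and earlier estimates depend on a Diophantine constant of the normal. Our main lemma (Lemma \ref{main}) writes the solution, for \emph{every} normal, as a series of explicit modes plus a remainder that decays faster than any power, with uniform bounds. Each mode is singular only at one pair of opposite normals. We replace the leading part of each mode by an exact solution of the homogenized system in $D$. This reduces \eqref{O} to a problem of type \eqref{F} with Lipschitz amplitudes, and no Diophantine condition is needed.

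Related ideas appear in several places. A reduction to the homogenized operator with oscillating data follows, with logarithmic loss and a non-explicit density, from the Poisson kernel expansion of Kenig, Lin and Shen \cite{KLS}, on which \cite{AKMP,SZ1} rest. An approximation of this kind is tested numerically in \cite{Mo}. Feldman and Zhang \cite{FZ} showed that the homogenized operator governs the layer near a rational normal.

\section{Preliminaries}

\subsection{Notation}
Constants $c,C$ never depend on $\e$, on points of $\overline D$, or on frequencies $m,n\in\Z^d$. We write $a\approx b$ if $ca\le b\le Ca$, and $\jm=1+|m|$. Repeated Greek indices are summed.

Let $\nu=\nu(y)$ be the inner unit normal at $y\in\Gamma$. Fix $\delta_0>0$ so that $x=y+\delta\nu(y)$, with $y\in\Gamma$ and $\delta=d(x)\le\delta_0$, defines smooth coordinates in a collar of $\Gamma$. Put $\zeta(x)=\zeta_0(d(x)/\sqrt\e)$, where $\zeta_0\in C_c^\infty([0,\delta_0))$ equals $1$ near $0$. For $y\in\Gamma$ set
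$$
e_m(y)=e^{2\pi im\cdot y/\e},\qquad \xi_m=\xi_m(y)=2\pi\big(m-(m\cdot\nu)\nu\big).
$$
For $m\ne0$ let $y_m^\pm$ be the two points where $\nu=\pm m/|m|$, and put $s_m(x)=\min_\pm|x-y_m^\pm|$. Thus $s_m(x)\ge d(x)$. Since the Gauss map is a diffeomorphism,
\begin{equation}\label{geom}
|\xi_m(y)|\approx|m|\,s_m(y),\qquad s_m(y+\delta\nu)\approx s_m(y)+\delta .
\end{equation}
With $\delta=d(x)$ and $s=s_m(x)$, define
\begin{gather*}
M_m(x)=\min\Big\{1,\ \Big(\frac{\e}{\delta s}\Big)^d+\frac{\e^{(d-1)/2}\,\delta}{s^d}\Big\},\qquad
h_m(x)=\frac{\e}{s+\sqrt\e}+\frac{\e}{\sqrt s},\\
f_m(x)=\Big(1+\frac{\delta s}{\e}\Big)^{-2}+\frac{\e}{(s+\sqrt\e)^2}+\frac{\e}{\sqrt{\delta s}} .
\end{gather*}
Put $\mathbf M=\sum_{m\ne0}|m|^{-d-1}M_m$, and define $\mathbf h$ and $\mathbf f$ in the same way.

We call a function $\Phi$ on $\Gamma$ \emph{regular} if for each $y_0\in\Gamma$ there is a linear map $\Phi'(y_0)$ on $\R^d$ such that, uniformly in $y,y_0\in\Gamma$, we have $\Phi(y_0)=O(1)$, $\Phi'(y_0)=O(1)$ and
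\begin{equation}\label{reg}
\Phi(y)-\Phi(y_0)-\Phi'(y_0)(y-y_0)=O\Big(\sum_{n\ne0}|n|^{-d-1}\frac{|y-y_0|^2}{s_n(y_0)+|y-y_0|}\Big).
\end{equation}
If $\Phi$ takes values in a Fr\'echet space, the bounds are required in each seminorm. If its values are linear operators between Fr\'echet spaces, then $\Psi=O(a)$ means the following: for each continuous seminorm $p$ there is a continuous seminorm $q$, independent of $y,y_0$, with $p(\Psi u)\le a\,q(u)$ for all $u$.

The sum in \eqref{reg} lies between $c|y-y_0|^2$ and $C|y-y_0|$. Hence smooth functions are regular, regular functions are Lipschitz, and products of regular families are regular. We shall use the following criterion.
\begin{itemize}
\item[(R)] If $\Phi$ is bounded and Lipschitz, and is $C^2$ away from $y_n^\pm$ with second derivatives $O(1/s_n)$, then $\Phi$ is regular. The constants increase by a factor of at most $C|n|^{d+1}$.
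\end{itemize}
Indeed, put $\Phi'(y_n^\pm)=0$, use Taylor's formula when $|y-y_0|\le cs_n(y_0)$, and use the Lipschitz bound otherwise.

\subsection{Preliminary tools}
Let $G$ and $P$ be the Green and Poisson kernels in $D$ of any of the systems \eqref{F}, \eqref{O}, \eqref{H}, and write $P[\phi](x)=\int_\Gamma P(x,y)\phi(y)\,d\sigma(y)$. The bounds
\begin{equation}\label{green}
\frac{|G(x,z)|}{d(z)}+|\nabla_zG(x,z)|\le C\,\frac{\min\{d(x),|x-z|\}}{|x-z|^d},\qquad |P(x,y)|\le\frac{C\,d(x)}{|x-y|^d}
\end{equation}
are classical for fixed operators. They hold uniformly in $\e$ by the theory of Avellaneda and Lin \cite{AL}; see also \cite{Sh}. In particular $\|P[\phi]\|_\infty\le C\|\phi\|_\infty$. From the same sources we take the interior Lipschitz estimate: if $A$ is periodic and $\dv(A\nabla u)=F$ in $B(0,R)$, then
\begin{equation}\label{lip}
\sup_{B(0,R/2)}|\nabla u|\le C\big(R^{-1}\sup|u|+R\sup|F|\big),
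\end{equation}
with $C$ independent of $R$. For the non-oscillating systems \eqref{F} and \eqref{H}, the bounds \eqref{green} and Schauder estimates in balls of radius $|x-y|/2$ give
\begin{equation}\label{poisson}
|\nabla_y^kP(x,y)|\le\frac{C_k\,d(x)}{|x-y|^{d+k}},\qquad |\nabla_x^kP(x,y)|\le\frac{C_k}{|x-y|^{d-1+k}}.
\end{equation}

\begin{lem}\label{pot}
For $m\ne0$ and $x\in D$,
$$
\int_\Gamma\frac{d(x)}{|x-y|^d}\,h_m(y)\,d\sigma(y)+\int_D\frac{\min\{d(x),|x-z|\}}{|x-z|^d}\,f_m(z)\,dz\le C(M_m+h_m)(x).
$$
\end{lem}

\begin{proof}
Put $\delta=d(x)$ and $s=s_m(x)$. The part of $\Gamma$ where $s_m(y)\ge s/2$ contributes at most $Ch_m(x)$. On the rest $|x-y|\ge s/2$, and the contribution is at most
$$
\frac{C\delta}{s^d}\int_0^s\Big(\frac{\e}{r+\sqrt\e}+\frac\e{\sqrt r}\Big)r^{d-2}\,dr .
$$
This is at most $Ch_m(x)$, except for the first term when $d=2$. That term gives at most $C\sqrt\e\,\delta/s\le CM_m(x)$.

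In the volume integral, the ball $B(x,\delta/2)$ contributes at most $C\delta f_m(x)\le Ch_m(x)$. The complement of the collar contributes at most $C\e\le Ch_m(x)$. At the remaining points $z=y+\tau\nu(y)$ we have $\tau\le3|x-z|$, so $|x-y|\le4|x-z|$. By \eqref{geom},
$$
\int_0^{\delta_0}f_m(y+\tau\nu)\,d\tau\le Ch_m(y),
$$
so this part is bounded by a multiple of the surface integral.
\end{proof}

\begin{lem}\label{wave}
Let $P$ be the Poisson kernel of \eqref{F} or \eqref{H}, and let $m\ne0$. Then
$$
|P[ae_m]|\le C\|a\|_{C^d(\Gamma)}M_m,\qquad |P[ae_m]|\le C\|a\|_{C^{0,1}(\Gamma)}(M_m+h_m).
$$
The first bound remains true with $\e/|m|$ in place of $\e$ in the definition of $M_m$.
\end{lem}

\begin{proof}
Normalize the norm of $a$ to be $1$. Put $\lambda=2\pi|m|/\e$, $\delta=d(x)$, $s=s_m(x)$ and
$$
\rho(y)=\min\{s_m(y),|x-y|\}.
$$
Since $\rho$ is $1$-Lipschitz, $\Gamma\setminus\{y_m^\pm\}$ has a cover of bounded overlap by caps with centers $y_j$ and radii $c\rho(y_j)$. There is a subordinate partition of unity whose derivatives of order $k$ are $O(\rho(y_j)^{-k})$. On each cap, $s_m(y)$ and $|x-y|$ are constant up to a factor $2$.

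Rescale the $j$-th cap to unit size. Up to an additive constant, the phase becomes $\Lambda\phi$ with $\Lambda=\lambda s_m(y_j)\rho(y_j)$. By \eqref{geom} and $\rho\le s_m$, the function $\phi$ is bounded in $C^\infty$ and $|\nabla\phi|\ge c$. If $\Lambda\ge1$ we integrate by parts $d$ times, using \eqref{poisson}. Summing over the caps gives
\begin{equation}\label{caps}
|P[ae_m](x)|\le C\int_\Gamma\frac{\delta}{|x-y|^d}\,\big(1+\lambda s_m(y)\rho(y)\big)^{-d}\,d\sigma(y).
\end{equation}
The right side is bounded. Where $|x-y|\le s/2$ we have $s_m(y)\rho(y)\ge s\delta/2$, so this region contributes at most $C(\lambda s\delta)^{-d}$. Elsewhere $s_m(y)\le3|x-y|$, so $\rho\ge s_m/3$, and the contribution is at most
$$
\frac{C\delta}{s^d}\int_\Gamma(1+\lambda s_m(y)^2)^{-d}\,d\sigma(y)\le \frac{C\delta}{s^d}\,\lambda^{-(d-1)/2}.
$$
This proves the assertions for $a\in C^d$.

If $a$ is only Lipschitz, we stop integrating by parts in a term as soon as a derivative falls on $a$. In the rescaled variables that derivative is $O(\rho(y_j))$. So on caps with $\Lambda\ge1$, the factor $\Lambda^{-d}$ is replaced by $\Lambda^{-d}+(\lambda s_m(y_j))^{-1}$. On such caps $s_m(y_j)\ge\lambda^{-1/2}$, whence $(\lambda s_m)^{-1}\le Ch_m$. Lemma \ref{pot} completes the proof.
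\end{proof}

In the rest of this section $A$ is periodic, and a bar denotes the mean over $\T^d$. We regard each $A^{\alpha\beta}$ as an $N\times N$ matrix. The correctors $\chi^\beta$ are the periodic matrices of mean zero that satisfy $\partial_\alpha(A^{\alpha\beta}+A^{\alpha\gamma}\partial_\gamma\chi^\beta)=0$. As usual \cite{BLP,Sh},
$$
A^{\alpha\beta}+A^{\alpha\gamma}\partial_\gamma\chi^\beta=\widehat A^{\alpha\beta}+\partial_\gamma\Theta^{\gamma\alpha\beta},
$$
where $\Theta$ is smooth, periodic and antisymmetric in $\gamma,\alpha$. The tensor $\widehat A$ is constant and elliptic, and $\widehat{A^*}=(\widehat A)^*$. With $B^{\alpha\gamma\beta}=A^{\alpha\gamma}\chi^\beta-\Theta^{\gamma\alpha\beta}$ we obtain, for every smooth $v$,
\begin{equation}\label{I1}
\dv A\nabla(v+\chi\nabla v)=\dv\widehat A\nabla v+\dv(B\nabla^2v).
\end{equation}
Write this identity of differential operators for $A^*$ and take formal adjoints. This gives smooth periodic tensors $\chi'$ and $B'$ such that, for every smooth $u$,
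\begin{equation}\label{I2}
-\dv\widehat A\nabla u=F+\dv(\chi'F)+\nabla^2:(B'\nabla u),\qquad\text{where }F=-\dv A\nabla u .
\end{equation}

For $|\nu|=1$ and $\xi\perp\nu$, consider the operators
$$
\sD=i\xi+\nu\partial_t,\qquad \widehat L=-\sD\cdot\widehat A\,\sD
$$
on the half-line $t>0$. If $\xi\ne0$, then $\widehat L$ is coercive on $H^1_0(0,\infty)$. So there is exactly one decaying solution of $\widehat Lz=0$ with given $z(0)$, and by translation invariance it has the form $e^{-tQ}z(0)$. The matrix $Q=Q(\nu,\xi)$ is smooth, and homogeneous of degree one in $\xi$. Division gives
$$
\widehat L=-a_\nu(\partial_t-Q_+)(\partial_t+Q),\qquad a_\nu=\widehat A^{\alpha\beta}\nu_\alpha\nu_\beta .
$$
By ellipticity $\widehat L$ has no imaginary characteristic roots. Exactly $N$ roots have negative real part, and these are the eigenvalues of $-Q$. Hence
$$
|e^{-tQ}|+|e^{-tQ_+}|\le Ce^{-c|\xi|t},\qquad t\ge0.
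$$
We put $Q(\nu,0)=0$. Fix $\eta\in C_c^\infty(1,2)$ with $\int\eta=1$, and define
$$
K_\xi z=\int\eta(\tau)\,e^{\tau Q(\nu,\xi/|\xi|)}z(\tau/|\xi|)\,d\tau\quad(\xi\ne0),\qquad K_0z=\lim_{t\to\infty}z(t).
$$
Then $K_\xi(e^{-tQ}z_0)=z_0$ for every vector $z_0$.

\begin{lem}\label{ode}
Let $\gamma>0$ and $w(t)=(1+t)^{-\gamma}$. Suppose that $z,F,H$ are smooth, that $z,z',H'=O((1+t)^{1/2})$, and that
$$
\widehat Lz=F+\sD^2:H,\qquad (1+t)^2|F|+|H|\le w .
$$
Then $|z(t)-e^{-tQ}K_\xi z|\le C_\gamma w(t)$, uniformly in $\nu$ and $\xi$.
\end{lem}

\begin{proof}
Put $\mu=|\xi|$ and $\tilde z=z+a_\nu^{-1}\nu_\alpha\nu_\beta H^{\alpha\beta}$. If $\mu=0$, then $\tilde z''=O((1+t)^{-2}w)$ and $\tilde z$ grows sublinearly. Integrating twice from infinity gives the claim.

If $\mu>0$, then
$$
(\partial_t-Q_+)(\partial_t+Q)\tilde z=k_1'+k_0,\qquad |k_1|\le C\mu w,\quad |k_0|\le C(\mu^2+(1+t)^{-2})w .
$$
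The function $(\partial_t+Q)\tilde z-k_1$ grows at most polynomially. It therefore equals $-\int_t^\infty e^{-(\tau-t)Q_+}(k_0+Q_+k_1)\,d\tau$, and so
$$
|(\partial_t+Q)\tilde z|\le C(\mu+(1+t)^{-1})\,w .
$$
Now apply Duhamel's formula with initial time $1/\mu$. For $t\le1/\mu$ the exponentials are bounded, and the integral term is $O(w(t))$. For $1/\mu\le\tau\le t$ we have $(1+\tau)^{-1}\le\mu$ and $w(\tau)\le(1+\mu(t-\tau))^\gamma w(t)$, so the integral term is again $O(w(t))$.

Thus $z=e^{-tQ}z_0+O(w)$ for some vector $z_0$. It follows that $|K_\xi z-z_0|\le Cw(1/\mu)$. Since $|e^{-tQ}|\,w(1/\mu)\le Cw(t)$, the lemma follows.
\end{proof}

From now on $P_0$ denotes the Poisson kernel of \eqref{H}. The next lemma compares a solution in $D$ with its half-space model.

\begin{lem}\label{der}
Let $\psi:\Gamma\to\mathbb C^N$ be regular with constants at most $1$, let $m\in\Z^d$, and put $v=P_0[\psi e_m]$. For $x=y+\delta\nu$ in the collar put
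$$
v^{(j)}(x)=\e^{-j}e_m(y)\,\big(\sD^je^{-tQ}\big)\psi(y),\qquad\text{evaluated at }\xi=\xi_m(y),\ t=\delta/\e .
$$
Then in $D$
$$
\e|\nabla v-\zeta v^{(1)}|\le C\jm^{d+2}\,\mathbf h,\qquad \e|\nabla^2v-\zeta v^{(2)}|\le C\jm^{d+2}\,\mathbf f .
$$
\end{lem}

\begin{proof}
Fix $x$, put $\delta=d(x)$, and let $y_0$ be a nearest boundary point. Let $a$ be the affine function $\psi(y_0)+\psi'(y_0)(\cdot-y_0)$. By \eqref{reg} and \eqref{poisson}, for $j=1,2$,
$$
|\nabla^jP_0[(\psi-a)e_m](x)|\le C\sum_{n\ne0}|n|^{-d-1}\int_\delta^C\frac{\rho^{1-j}\,d\rho}{s_n(y_0)+\rho}
\le C\sum_{n\ne0}|n|^{-d-1}\frac{\delta^{(1-j)/2}}{\sqrt{s_n(x)}} .
$$
These terms obey the required bounds, so we may replace $\psi$ by $a$. This does not change $v^{(j)}(x)$. If $m=0$, then $v=a$ and $v^{(j)}=0$, and we are done.

Let $m\ne0$, $\lambda=2\pi|m|/\e$, $r=s_m(x)+\lambda^{-1/2}$ and $\Lambda=\lambda r^2\ge1$. We claim that
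\begin{equation}\label{wkb}
|\nabla^jv(x)-\zeta v^{(j)}(x)|\le Cr^{-j}\big(1+\Lambda^{j-1}e^{-c\lambda r\delta}\big),\qquad j=1,2.
\end{equation}
After multiplication by $\e$, the right side is at most $C|m|h_m$ for $j=1$ and $C|m|f_m$ for $j=2$. So \eqref{wkb} implies the lemma. In its proof we use that $|v|\le C$ and
$$
|v^{(j)}(x)|\le C(\lambda s_m(y_0))^je^{-c\lambda s_m(y_0)\delta}.
$$
Let $c_1$ be a small constant.

\smallskip\noindent\textbf{Case 1.} $\delta\ge c_1r$. By interior estimates, both terms on the left of \eqref{wkb} are $O(\delta^{-j})$.

\smallskip\noindent\textbf{Case 2.} $s_m(x)\le\lambda^{-1/2}$. The derivatives of order $k$ of $ae_m$ on $\Gamma\cap B(x,r)$ are $O(r^{-k})$. By Schauder estimates, both terms are $O(r^{-j})$.

\smallskip\noindent\textbf{Case 3.} $\delta<c_1r$ and $s_m(x)>\lambda^{-1/2}$. Now $s_m\approx r$ within distance $cr$ of $y_0$. If $\zeta(x)\ne1$, then $\delta\ge c\lambda^{-1/2}$ and $|v^{(j)}(x)|\le Cr^{-j}\Lambda^je^{-c\sqrt\Lambda}\le Cr^{-j}$. So we may omit $\zeta$.

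Take collar coordinates centered at $y_0$ and divide them by $r$. Call the result $(Y,T)$, so that $x=(0,\delta/r)$. In a half-ball of fixed small radius, the coefficients of the rescaled system are bounded in $C^\infty$. There $e_m=e_m(y_0)e^{i\Lambda\phi(Y)}$, with $\phi$ bounded in $C^\infty$ and $|\nabla\phi|\approx1$. We look for an approximate solution
\begin{equation}\label{app}
\tilde v=e_m\sum_{k=0}^3\Lambda^{-k}p_k(Y,\tau),\qquad\tau=\Lambda T.
\end{equation}
Expand the coefficients by Taylor's formula in $T=\tau/\Lambda$ and collect powers of $\Lambda$. This gives the equations
$$
\widehat Lp_0=0,\quad p_0|_{\tau=0}=a,\qquad\quad \widehat Lp_k=F_k,\quad p_k|_{\tau=0}=0\quad(k=1,2,3).
$$
Here $\widehat L$ acts in $\tau$ and has frequency $\xi=\xi_m/(2\pi|m|r)$, so $|\xi|\approx1$. Each $F_k$ is a combination of derivatives of $p_0,\dots,p_{k-1}$ with coefficients polynomial in $\tau$. The equations have solutions that decay exponentially in $\tau$ with all derivatives, uniformly in the parameters, and $p_0=e^{-\tau Q}a$.

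The residual of $\tilde v$ has the form $\Lambda^{-2}e^{i\Lambda\phi}q(Y,T,\Lambda T)$, where $q$ and its derivatives are bounded. So the residual is bounded in $C^1$. Since $v-\tilde v$ is bounded and vanishes on $T=0$, Schauder estimates bound it in $C^2$ on a smaller half-ball, which contains $x$ if $c_1$ is small. In the original variables, $|\nabla^j(v-\tilde v)(x)|\le Cr^{-j}$. Finally, differentiating \eqref{app} gives
$$
r^j|\nabla^j\tilde v(x)-v^{(j)}(x)|\le C(\Lambda^{j-1}+\Lambda^jT)e^{-c\Lambda T}.
$$
As $\Lambda T=\lambda r\delta$, this proves \eqref{wkb}.
\end{proof}

\subsection{The half-space problem}
All objects below depend on $y\in\Gamma$ through $\nu=\nu(y)$, and all bounds are uniform in $y$. For functions of $(\theta,t)\in\T^d\times[0,\infty)$ put
$$
\cD=\nabla_\theta+\nu\partial_t,\qquad \cL=-\cD\cdot A(\theta)\cD .
$$
The gradient of $x\mapsto U(\theta+x,t+\nu\cdot x)$ is given by $\cD U$. Hence \eqref{I1} and \eqref{I2} hold with $\cD$ in place of $\nabla$. We expand functions as
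$$
U=\sum_mE_mU_m(t),\qquad E_m=e^{2\pi im\cdot(\theta-t\nu)} .
$$
On the coefficient $U_m$, the operator $\cD$ acts as $\sD$ with $\xi=\xi_m$. We write $KU$ for the sequence $(K_{\xi_m}U_m)_{m\in\Z^d}$.

Let $\cS_\beta$ be the space of smooth functions that are $O((1+t)^{-\beta})$ together with each of their derivatives, and let $\cS=\bigcap_\beta\cS_\beta$. Let $\mathfrak s$ be the space of rapidly decreasing sequences $(\psi_m)_{m\in\Z^d}$ in $\mathbb C^N$. Put
$$
\mathcal X=\mathfrak s\times\cS,\qquad\mathcal Y=\cS\times C^\infty(\T^d).
$$
These Fr\'echet spaces do not depend on $y$. We begin with the energy estimate of \cite{GM1,GM2}.

\begin{lem}\label{energy}
For $(F,\phi)\in\mathcal Y$ the problem
\begin{equation}\label{half}
\cL U=F,\qquad U(\cdot,0)=\phi,\qquad\cD U\in L^2
\end{equation}
has a unique smooth solution. The solution operator is continuous from $\mathcal Y$ to $\cS_{-1/2}$, uniformly in $y$.
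\end{lem}

\begin{proof}
After subtracting an extension of $\phi$, we may take $\phi=0$. The substitution $\theta\to\theta+t\nu$ turns $\nu\cdot\cD$ into $\partial_t$. So Hardy's inequality $\|U/t\|_2\le2\|\cD U\|_2$ holds when $U(\cdot,0)=0$. The Lax--Milgram lemma gives a unique solution, with $\|\cD U\|_2\le C\|tF\|_2$.

Difference quotients in $\theta$ commute with $\cD$ and preserve the boundary condition. By induction they give bounds for all $\|\partial_\theta^\alpha\cD U\|_2$. Since $A^{\alpha\beta}\nu_\alpha\nu_\beta$ is invertible, the equation then bounds $\cD U$ in every $H^k$. Integrating $\nu\cdot\cD U$ from $t=0$ and using the Cauchy--Schwarz and Sobolev inequalities gives $U\in\cS_{-1/2}$.
\end{proof}

Next we construct the modes. Consider smooth functions $b(\nu,\xi,\theta,t)$, where $(\nu,\xi)$ lies in the tangent bundle of the unit sphere and $\xi\ne0$. We say that $b\in\Sigma^k$ if, in a fixed finite family of local trivializations,
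$$
|\nabla_{\nu,\xi}^l\,\partial_\theta^\alpha\,\partial_t^jb|\le C(1+|\xi|)^C\,|\xi|^{k+j-l}\,(1+|\xi|t)^{-q}
$$
for all $l,\alpha,j,q$, with $C$ depending on these indices. Note that
\begin{equation}\label{trade}
|\xi|\,(1+|\xi|t)^{-1}\le(1+|\xi|)(1+t)^{-1}.
\end{equation}
Hence an element of $\Sigma^\infty=\bigcap_k\Sigma^k$, extended by zero to $\xi=0$, is a smooth $\cS$-valued function of $(\nu,\xi)$ whose derivatives grow at most polynomially.

We call $b$ \emph{homogeneous of degree $k$} if it is a smooth $\cS$-valued function for $\xi\ne0$ and $b(\nu,r\xi,\theta,t/r)=r^kb(\nu,\xi,\theta,t)$ for $r>0$. Such a function lies in $\Sigma^k$. Put
$$
b_0=e^{-tQ},\qquad L=-(\nabla_\theta+\sD)\cdot A(\theta)(\nabla_\theta+\sD).
$$

\begin{lem}\label{modes}
There are matrix-valued functions $b\in\Sigma^0$ and $\bar b_1\in\Sigma^1$, the latter independent of $\theta$, such that
$$
Lb\in\Sigma^\infty,\qquad K_\xi\bar b=I,\qquad b-b_0-\chi\sD b_0-\bar b_1\in\Sigma^2 .
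$$
\end{lem}

\begin{proof}
We use the two-scale expansion \cite{BLP} to all orders. Write $L=L^0+L^1+L^2$, where $L^j$ contains $j$ factors $\sD$. We seek $b_k$, homogeneous of degree $k$, with
$$
L^0b_k+L^1b_{k-1}+L^2b_{k-2}=0\qquad(b_{-1}=b_{-2}=0).
$$
When solvable on $\T^d$, this equation gives $b_k=\bar b_k+\chi\sD\bar b_{k-1}+\tilde b_k$. Here $\tilde b_k$ has mean zero and is determined by $\bar b_0,\dots,\bar b_{k-2}$, and $\tilde b_1=0$. The solvability condition for the equation with index $k+2$ is then $\widehat L\bar b_k=F_k$. Here $F_0=0$, and $F_k$ is homogeneous of degree $k+2$ and determined by $\bar b_0,\dots,\bar b_{k-1}$.

For $k=0$ the condition holds with our choice of $b_0$. For $k\ge1$, take the decaying solution $z$ with $z(0)=0$ and put $\bar b_k=z-b_0K_\xi z$. This is homogeneous of degree $k$, and $K_\xi\bar b_k=0$.

Let $\varphi\in C_c^\infty(\R)$ equal $1$ near $0$, and set $b=b_0+\sum_{k\ge1}\varphi(|\xi|/r_k)b_k$. If $r_k\to0$ fast enough, then $b-\sum_{k<n}b_k\in\Sigma^n$ for all $n$, as in Borel's lemma. The three assertions follow.
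\end{proof}

We put $b=I$ at $\xi=0$ and define
$$
S\psi=\sum_{m\in\Z^d}E_m\,b(\nu,\xi_m,\theta,t)\,\psi_m,\qquad\psi\in\mathfrak s .
$$
Then $S$ maps $\mathfrak s$ to $\cS_0$. Since $(\nabla_\theta+\sD)b\in\Sigma^1$, \eqref{trade} shows that $\cD S\psi=O((1+t)^{-1})$, so $\cD S\psi\in L^2$. For $(\psi,Z)\in\mathcal X$ and $U=S\psi+Z$, define
$$
\kappa=KU-\psi,\qquad \cT(\psi,Z)=\big(\cL U,\,U(\cdot,0)\big),\qquad \Pi(\psi,Z)=(\psi+\kappa,\,Z-S\kappa).
$$

\begin{lem}\label{flat}
Put $\mu_m=\min\{1,|\xi_m|\}$. For every $k\ge1$,
\begin{equation}\label{kappa}
|\kappa_m|\le C_k\jm^{-k}\mu_m^k,
\end{equation}
where $C_k$ is a continuous seminorm of $(\psi,Z)$ independent of $y$. The operators $\cT:\mathcal X\to\mathcal Y$ and $\Pi:\mathcal X\to\mathcal X$ are regular functions of $y$.
\end{lem}

\begin{proof}
The operator $\cL:\cS\to\cS$ is smooth in $y$. So is $\cL S:\mathfrak s\to\cS$, because $\cL(E_mb)=E_mLb$ and $Lb\in\Sigma^\infty$. At $t=0$ we have $E_m=e^{2\pi im\cdot\theta}$ and $b_0=I$, while $b-b_0\in\Sigma^1$. Thus (R) applies to each term of $S\psi(\cdot,0)$ with $m\ne0$, with constants polynomial in $m$. The term $m=0$ is constant. Hence $\cT$ is regular.

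We turn to $\kappa$. If $\xi_m=0$, then $\kappa_m=0$. Indeed, $Z$ and the modes with $\xi_n\ne0$ tend to zero as $t\to\infty$, and the other modes equal $E_n\psi_n$. If $\xi_m\ne0$, then $K_\xi\bar b=I$ gives
\begin{equation}\label{kappasum}
\kappa_m=K_{\xi_m}Z_m+\sum_{n\ne0,m}\kappa_{mn}\psi_n,
\end{equation}
where
$$
\kappa_{mn}=\int e^{i\omega\tau}\eta(\tau)\,e^{\tau Q(\nu,\xi_m/|\xi_m|)}\,\hat b\Big(\nu,\xi_n,m-n,\frac{\tau}{|\xi_m|}\Big)d\tau,\qquad\omega=\frac{2\pi(m-n)\cdot\nu}{|\xi_m|},
$$
and $\hat b$ denotes the Fourier coefficient in $\theta$. The term $K_{\xi_m}Z_m$ involves $Z$ only at $t\ge1/|\xi_m|$. It therefore satisfies \eqref{kappa}, and so do its $y$-derivatives. We claim that
\begin{equation}\label{kmn}
|\nabla_y^j\kappa_{mn}|\le C_k\,\mu_m^k\,|m-n|^{-k}\,|n|^{C_k}\,|\xi_n|^{1-j},\qquad j=0,1,2 .
\end{equation}

Since $m\ne n$, we may replace $b$ by $b-b_0\in\Sigma^1$ in $\kappa_{mn}$. Differentiate under the integral sign and use $|m|\le2|m-n||n|$. We find that $\nabla_y^j\kappa_{mn}=\int e^{i\omega\tau}a(\tau)\,d\tau$, where $a\in C_c^\infty(1,2)$ and
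$$
\|a\|_{C^k}\le C_k\,\mu_m^{-4}\,|m-n|^{-k}\,|n|^{C_k}\,|\xi_n|^{1-j}\Big(1+\frac{|\xi_n|}{|\xi_m|}\Big)^{-k}
$$
for every $k$. This proves \eqref{kmn} when $|\xi_m|\ge1$. If $|\xi_m|<1$, splitting $m-n$ into normal and tangential parts gives
$$
2\pi\le2\pi|m-n|\le|\omega||\xi_m|+|\xi_m|+|\xi_n| .
$$
So either $|\xi_n|/|\xi_m|\ge1/\mu_m$ or $|\omega|\ge1/\mu_m$. In the first case \eqref{kmn} follows directly. In the second it follows by repeated integration by parts in $\tau$.

Summing \eqref{kmn} against the rapidly decreasing sequence $\psi$ gives \eqref{kappa}. By \eqref{kmn}, each $\kappa_{mn}$ extends by zero across the zeros of $\xi_m$ and $\xi_n$ to a function to which (R) applies with index $n$. Hence $(\psi,Z)\mapsto\kappa\in\mathfrak s$ is regular.

Finally, in each seminorm of $\cS$, the function $E_mb(\nu,\xi_m,\cdot,\cdot)$ and its first two $y$-derivatives are bounded by a power of $\jm/\mu_m$. This loss is absorbed by the bounds just proved for the terms of \eqref{kappasum}. Therefore $(\psi,Z)\mapsto S\kappa\in\cS$ is regular too.
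\end{proof}

We can now prove the main lemma.

\begin{lem}\label{main}
Let $U$ solve \eqref{half}. Then $\psi=KU$ belongs to $\mathfrak s$, and $Z=U-S\psi$ belongs to $\cS$. The operator $\cR:\mathcal Y\to\mathcal X$, $\cR(F,\phi)=(\psi,Z)$, is a regular function of $y$.
\end{lem}

\begin{proof}
\textbf{Step 1.} Suppose that $V\in\cS_\beta$ with $\beta\ge-1/2$, and that $\cL V\in\cS$. We show that $\cD V\in\cS_{\beta+1}$ and that, for all $k$,
\begin{equation}\label{gain}
|V_m(t)-e^{-tQ(\nu,\xi_m)}(KV)_m|\le C_k\jm^{-k}(1+t)^{-\beta-1}.
\end{equation}

The operator $\partial_t$ commutes with $\cL$. For $t\ge4$, the function
$$
x\mapsto(\partial_t^jV)(\theta+x,t+\nu\cdot x)
$$
is therefore $O(t^{-\beta})$ in $B(0,t/2)$ and solves a periodic system there, with a right side that is rapidly small together with its derivatives. By \eqref{lip}, its gradient is $O(t^{-\beta-1})$ in $B(0,1)$. Schauder estimates in $B(0,1)$ then give $\cD^l\partial_t^jV=O(t^{-\beta-1})$ for all $l\ge1$ and $j\ge0$. Since $\nabla_\theta=\cD-\nu\partial_t$, we obtain $\cD V\in\cS_{\beta+1}$.

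By \eqref{I2}, $-\cD\cdot\widehat A\cD V=F_1+\cD^2:H$ with $F_1\in\cS$ and $H\in\cS_{\beta+1}$. Take the coefficient of $E_m$ and apply Lemma \ref{ode} with $\gamma=\beta+1$. This gives \eqref{gain}.

\smallskip\noindent
\textbf{Step 2.} By Lemma \ref{energy}, Step 1 applies to $U$ with $\beta=-1/2$. Setting $t=0$ in \eqref{gain} shows that $\psi=KU\in\mathfrak s$. Hence $Z\in\cS_{-1/2}$ and $\cL Z\in\cS$. Moreover $KZ=\psi-KS\psi$ satisfies \eqref{kappa}. By \eqref{trade},
$$
|e^{-tQ(\nu,\xi_m)}(KZ)_m|\le C_k\jm^{-k}(1+t)^{-k}\qquad\text{for all }k.
$$
Suppose that $Z\in\cS_\beta$. Then \eqref{gain} shows that $Z$ and all its $\theta$-derivatives are $O((1+t)^{-\beta-1})$. Since $\cD Z\in\cS_{\beta+1}$ and $\partial_t=\nu\cdot(\cD-\nabla_\theta)$, we get $Z\in\cS_{\beta+1}$. By induction $Z\in\cS$.

Every estimate used so far is linear in the data, involves finitely many seminorms, and is uniform in $y$. Thus $\cR=O(1)$ in the sense of Section 2.1.

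\smallskip\noindent
\textbf{Step 3.} By construction $\cT\cR=I$. By the uniqueness in Lemma \ref{energy}, $\cR\cT=\Pi$, and so $\Pi\cR=\cR$. Showing the dependence on $y$ by a subscript, we obtain
$$
\cR_y-\cR_{y_0}=\cR_y(\cT_{y_0}-\cT_y)\cR_{y_0}+(\Pi_y-\Pi_{y_0})\cR_{y_0}.
$$
By Lemma \ref{flat} and Step 2, the right side is $O(|y-y_0|)$. We may therefore replace $\cR_y$ by $\cR_{y_0}$ on the right, at the cost of $O(|y-y_0|^2)$. Inserting the expansions \eqref{reg} of $\cT$ and $\Pi$ gives \eqref{reg} for $\cR$.
\end{proof}

\section{Proofs of the theorems}

\noindent\textbf{Proof of Theorems \ref{T1} and \ref{T3}.} We shall prove that
\begin{equation}\label{fine}
|u_\e-u_0|\le C\,\mathbf M\ \text{ for \eqref{F}},\qquad\quad |u_\e-u_0|\le C(\mathbf M+\mathbf h)\ \text{ for \eqref{O}}.
\end{equation}
Since $s_m(x)\ge d(x)$, we have $M_m\le2\e^{(d-1)/2}d(x)^{1-d}$ and $h_m\le C\e/d(x)$. So \eqref{fine} implies Theorem \ref{T1} for smooth $g$.

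\smallskip\noindent
\textbf{Step 1. Fixed operator.} Write $g(y,\theta)=\sum_mc_m(y)e^{2\pi im\cdot\theta}$. Then $u_\e-u_0=\sum_{m\ne0}P[c_me_m]$, and Lemma \ref{wave} gives \eqref{fine}. If $g=g(\theta)$, the last assertion of that lemma and the Cauchy--Schwarz inequality give
$$
|u_\e(x)-u_0(x)|\le C\,\frac{\e^{(d-1)/2}}{d(x)^{d-1}}\sum_{m\ne0}\frac{|c_m|}{|m|^{(d-1)/2}}\le C\,\frac{\e^{(d-1)/2}}{d(x)^{d-1}}\,\|\nabla g\|_{L^2(\T^d)} .
$$
By approximation this extends to $g\in C^1$.

\smallskip\noindent
\textbf{Step 2. An approximate solution of \eqref{O}.} For $y\in\Gamma$, let $U(y;\theta,t)$ solve \eqref{half} with $F=0$ and $\phi=g(y,\cdot)$. By Lemma \ref{main}, $U=S\psi+Z$, where $y\mapsto(\psi,Z)\in\mathcal X$ is regular. In particular each $\psi_m$ is regular, with constants that decrease rapidly in $m$. Define
$$
V=\sum_mE_m\,e^{-tQ(\nu,\xi_m)}\psi_m,\qquad W=U-V-\chi\cD V,\qquad J=A\cD W+B\cD^2V .
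$$
Since $\cL U=0$ and $\cD\cdot\widehat A\cD V=0$, identity \eqref{I1} gives
\begin{equation}\label{divJ}
\cD\cdot J=0.
\end{equation}

By Lemma \ref{modes}, $W-Z$ and $J-A\cD Z$ have the form $\sum_{m\ne0}E_m\,a(\nu,\xi_m,\theta,t)\,\psi_m$, with $a\in\Sigma^1$ and $a\in\Sigma^2$ respectively. The derivatives of $\nu$ are orthogonal to $\nu$, so $|\nabla_yE_m|\le Ct|\xi_m|$. Hence $W$ and $J$ are Lipschitz in $y$, and \eqref{geom} and \eqref{trade} give
\begin{multline}\label{WJ}
|\cD V|+(1+t)|W|+|\nabla_yW|+(1+t)^2|J|+(1+t)|\nabla_yJ|\\
\le C\sum_{m\ne0}|m|^{-d-1}(1+s_m(y)t)^{-d}.
\end{multline}

For a function $\Phi(y;\theta,t)$ and $x=y+\delta\nu$ in the collar, write $\Phi^\e(x)=\Phi(y;x/\e,\delta/\e)$. Since $\nabla d(x)=\nu$, we have almost everywhere
\begin{equation}\label{chain}
\nabla\Phi^\e=\e^{-1}(\cD\Phi)^\e+O(|\nabla_y\Phi|^\e).
\end{equation}
On the support of $\zeta$ we have $\delta^2\le C\e$, so $1+s_m(y)\delta/\e\approx1+s_m(x)\delta/\e$. There the right side of \eqref{WJ}, with $t=\delta/\e$, is at most $C\min\{\mathbf M,\mathbf f\}(x)$.

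Now set
$$
v=\sum_mP_0[\psi_me_m],\qquad w=v+\e\chi(x/\e)\nabla v+\zeta W^\e .
$$
Since $E_m^\e(x)=e_m(y)$, we have $v=V^\e$ on $\Gamma$. Summing Lemma \ref{der} over $m$ gives
\begin{equation}\label{vV}
|\e\nabla v-\zeta(\cD V)^\e|\le C\mathbf h,\qquad|\e\nabla^2v-\e^{-1}\zeta(\cD^2V)^\e|\le C\mathbf f .
\end{equation}
By Lemma \ref{wave}, \eqref{WJ} and \eqref{vV},
\begin{equation}\label{w0}
|w-P_0[\psi_0]|\le\sum_{m\ne0}|P_0[\psi_me_m]|+C\e|\nabla v|+|\zeta W^\e|\le C(\mathbf M+\mathbf h).
\end{equation}

\smallskip\noindent
\textbf{Step 3. The error.} On $\Gamma$ we have $u_\e=U^\e$. So by \eqref{vV},
$$
|w-u_\e|=\big|\chi(x/\e)\big(\e\nabla v-(\cD V)^\e\big)\big|\le C\mathbf h\qquad\text{a.e. on }\Gamma .
$$
In $D$, identity \eqref{I1} gives
$$
\dv\big(A(x/\e)\nabla(w-u_\e)\big)=\dv\big(\e B(x/\e)\nabla^2v+A(x/\e)\nabla(\zeta W^\e)\big)=\dv H+H_0,
$$
where $H_0=\e^{-1}\dv(\zeta J^\e)$ and
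$$
H=B(x/\e)\big(\e\nabla^2v-\e^{-1}\zeta(\cD^2V)^\e\big)+A(x/\e)\big(\nabla(\zeta W^\e)-\e^{-1}\zeta(\cD W)^\e\big).
$$
On the support of $\nabla\zeta$ we have $|\nabla\zeta|\le C\e^{-1/2}\le Ct$, where $t=d(x)/\e$. Both $H_0$ and the second term of $H$ vanish off the support of $\zeta$. By \eqref{chain}, the second term of $H$ is $O(t|W|+|\nabla_yW|)$. By \eqref{chain} and \eqref{divJ}, $d(x)H_0=O(t^2|J|+t|\nabla_yJ|)$. Thus \eqref{WJ} and \eqref{vV} give
$$
|H|+d(x)|H_0|\le C\mathbf f .
$$

The function $\mathbf f$ is locally bounded and belongs to $L^{3/2}(D)$. So $w$ is locally Lipschitz and belongs to $W^{1,3/2}(D)$, and Green's representation formula applies to $w-u_\e$. By \eqref{green} and Lemma \ref{pot},
$$
|w-u_\e|(x)\le C\int_\Gamma\frac{d(x)\,\mathbf h(y)}{|x-y|^d}\,d\sigma(y)+C\int_D\frac{\min\{d(x),|x-z|\}}{|x-z|^d}\,\mathbf f(z)\,dz\le C(\mathbf M+\mathbf h)(x).
$$
Together with \eqref{w0}, this gives $|u_\e-P_0[\psi_0]|\le C(\mathbf M+\mathbf h)$. Letting $\e\to0$ identifies $u_0=P_0[\psi_0]$, that is, $g^*=\psi_0$. This proves \eqref{fine}. Since $\psi_0$ is regular, it is Lipschitz, which proves Theorem \ref{T3}. \hfill$\square$

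\bigskip\noindent
\textbf{Proof of Theorem \ref{T2}.} The functions $u_\e$ and $u_0$ are uniformly bounded. Hence \eqref{fine} gives $|u_\e-u_0|\le C\mathbf M+C\min\{1,\mathbf h\}$. For the second term,
$$
\int_D\min\{1,\mathbf h\}^p\le\int_D\mathbf h\le C\e .
$$
By Minkowski's inequality it remains to bound $\|M_m\|_{L^p}$ uniformly in $m$. The set $\{s_m\le\sqrt\e\}$ has volume at most $C\e$. For $r\ge\sqrt\e$,
$$
\int_{\{r\le s_m\le2r\}}M_m^p\,dx\le C\e\,r^{d-2}+Cr^d\Big(\frac{\sqrt\e}{r}\Big)^{p(d-1)} .
$$
We sum over dyadic $r$ between $\sqrt\e$ and $\operatorname{diam}D$. If $d\ge3$, then $p(d-1)\ge2$, so both terms are $O(\e r^{d-2})$ and the sum is $O(\e)$. If $d=2$, the first terms add up to $O(\e|\log\e|)$. The second terms add up to $O(\e^{p/2})$ for $p<2$, and to $O(\e|\log\e|)$ for $p\ge2$. \hfill$\square$

\bigskip\noindent
\textbf{Proof of Theorem \ref{T4}.} Let $P$ be the harmonic Poisson kernel of the ball, $\lambda=2\pi/\e$, and $v=P[e^{i\lambda y_d}]$. On $\Gamma$ write $y_d=\cos\vartheta$ with $0\le\vartheta\le\pi$, so that $s_{\mathbf e}(y)\approx\sin\vartheta$.

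\smallskip
(a) Here $u_\e=v$ and $u_0=0$. Let $\delta=d(x)$ be small and $|x-\mathbf e|\le2\delta$. Split the Poisson integral with a smooth cutoff at scale $\delta$ that equals $1$ on $B(\mathbf e,\delta)$. Since $P(x,\mathbf e)\approx\delta^{1-d}$, stationary phase \cite[Theorem 7.7.5]{Ho}, applied after rescaling by $\delta$, shows that the piece near $\mathbf e$ has modulus at least $c(\lambda\delta^2)^{-(d-1)/2}$ once $\lambda\delta^2$ is large.

The proof of \eqref{caps} bounds the other piece by the integral in \eqref{caps} over $|y-\mathbf e|\ge c\delta$. The upper hemisphere contributes $O((\lambda\delta^2)^{-d})$ and the lower one $O(\delta\lambda^{-(d-1)/2})$. Both are negligible if $C\sqrt\e\le\delta\le c$. This proves the pointwise lower bound. Taking $\delta$ in a fixed interval gives $\|v\|_{L^p}\ge c\e^{1/2}$ when $d=2$.

Next, if $\sin\vartheta\ge\sqrt\e$, then \eqref{wkb} gives $|\nabla v|\le C\lambda\sin\vartheta$ along the normal at $y$. Since $|v|=1$ on $\Gamma$, we have $|v|\ge1/2$ up to depth $c\e/\sin\vartheta$. Hence
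$$
\|v\|_{L^p}^p\ge c\e\int_{\{\sin\vartheta\ge\sqrt\e\}}\frac{d\sigma}{\sin\vartheta}.
$$
This is at least $c\e$ for $d\ge3$, as in \cite{ASS2}, and at least $c\e|\log\e|$ for $d=2$.

\smallskip
(b) Take $g=(e^{2\pi i\theta_d},0)$ and the system
$$
\Delta u^1=0,\qquad\Delta u^2=\sum_{\alpha<d}\partial_\alpha\big(\sin(\lambda x_d)\,\partial_\alpha u^1\big)-\partial_d\big(\sin(\lambda x_d)\,\partial_du^1\big).
$$
It has the form \eqref{O} and satisfies assumption ii with $c=1/2$. Direct differentiation shows that the solution is
$$
u_\e^1=v,\qquad u_\e^2=z-P[z|_\Gamma],\qquad\text{where }z=\lambda^{-1}\cos(\lambda x_d)\,\partial_dv .
$$
Write the outer normal derivative of $v$ on $\Gamma$ as $(\lambda\sin\vartheta+q_\lambda)e^{i\lambda y_d}$. By \eqref{wkb}, $|q_\lambda|\le C/(\sin\vartheta+\lambda^{-1/2})$. Splitting $\partial_d$ into normal and tangential parts gives
\begin{equation}\label{zb}
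z|_\Gamma=\tfrac12\big(1+e^{2i\lambda\cos\vartheta}\big)\big(e^{i\vartheta}\sin\vartheta+\lambda^{-1}q_\lambda\cos\vartheta\big).
\end{equation}
Since $v\to0$ locally uniformly, $\lambda z\to0$ at each point of $D$. Letting $\lambda\to\infty$, we find $g^*=(0,-\frac12e^{i\vartheta}\sin\vartheta)$. This function is not differentiable at $\mathbf e$.

Now let $d\ge3$. We compute $\lim q_\lambda$ at a fixed point $y\ne\pm\mathbf e$. With $T=-\log|x|$, on axially symmetric functions we have
$$
|x|^2\Delta=\partial_T^2-(d-2)\partial_T+\partial_\vartheta^2+(d-2)\cot\vartheta\,\partial_\vartheta .
$$
Construct $\tilde v=e^{i\lambda\cos\vartheta}\sum_{k\le3}\lambda^{-k}p_k(\vartheta,\lambda T)$ near $y$ as in \eqref{app}. Then $p_0=e^{-\tau\sin\vartheta}$, $p_1|_{\tau=0}=0$, and
$$
(\sin^2\vartheta-\partial_\tau^2)p_1=\big[(d-2)\sin\vartheta+2i\tau\sin\vartheta\cos\vartheta-i(d-1)\cos\vartheta\big]p_0 .
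$$
Multiplying by $p_0$ and integrating in $\tau$ gives $\partial_\tau p_1|_{\tau=0}=\frac{d-2}2(1-i\cot\vartheta)$. Near $y$, the difference $v-\tilde v$ is bounded in $C^2$ and tends to zero pointwise, so it tends to zero in $C^1$. Therefore
$$
q_\lambda\to\tfrac{d-2}{2}(i\cot\vartheta-1).
$$
Since $1/\sin\vartheta$ is integrable for $d\ge3$, the convergence also holds in $L^1(\Gamma)$.

Fix $x=r\mathbf e$. One integration by parts in $\vartheta$ and the Riemann--Lebesgue lemma show that $\lambda P[e^{2i\lambda\cos\vartheta}e^{i\vartheta}\sin\vartheta](x)\to0$; the boundary terms vanish because $d\sigma$ contains the factor $\sin^{d-2}\vartheta$. Also $P[e^{2i\lambda\cos\vartheta}q_\lambda\cos\vartheta](x)\to0$, by the convergence in $L^1$. So \eqref{zb} gives
$$
\lim_{\lambda\to\infty}\lambda\,\operatorname{Im}(u_\e^2-u_0^2)(x)=-\frac{d-2}{4}\,P\Big[\frac{\cos^2\vartheta}{\sin\vartheta}\Big](x).
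$$
The last integrand is nonnegative, and the cap $\vartheta\le d(x)$ alone contributes at least $c/d(x)$. \hfill$\square$

\begin{thebibliography}{99}\footnotesize

\bibitem{ASS1} H. Aleksanyan, H. Shahgholian, P. Sj\"olin, Applications of Fourier analysis in homogenization of Dirichlet problem I. Pointwise estimates, \emph{J. Differential Equations} 254 (2013); arXiv:1205.5210.

\bibitem{ASS2} H. Aleksanyan, H. Shahgholian, P. Sj\"olin, Applications of Fourier analysis in homogenization of Dirichlet problem II. $L^p$ estimates, \emph{Arch. Ration. Mech. Anal.} 215 (2015); arXiv:1209.0483.

\bibitem{AKMP} S. Armstrong, T. Kuusi, J.-C. Mourrat, C. Prange, Quantitative analysis of boundary layers in periodic homogenization, \emph{Arch. Ration. Mech. Anal.} 226 (2017); arXiv:1607.06716.

\bibitem{AL} M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987), 803--847.

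\bibitem{BLP} A. Bensoussan, J.-L. Lions, G. Papanicolaou, \emph{Asymptotic Analysis for Periodic Structures}, North-Holland, 1978.

\bibitem{FZ} W. M. Feldman, Y. P. Zhang, Continuity properties for divergence form boundary data homogenization problems, \emph{Anal. PDE} 12 (2019); arXiv:1801.10604.

\bibitem{GM1} D. G\'erard-Varet, N. Masmoudi, Homogenization in polygonal domains, \emph{J. Eur. Math. Soc.} 13 (2011), 1477--1503.

\bibitem{GM2} D. G\'erard-Varet, N. Masmoudi, Homogenization and boundary layers, \emph{Acta Math.} 209 (2012), 133--178.

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{KLS} C. E. Kenig, F. Lin, Z. Shen, Periodic homogenization of Green and Neumann functions, \emph{Comm. Pure Appl. Math.} 67 (2014), 1219--1262.

\bibitem{Mo} S. Moskow, A cell problem for the boundary density and approximation of boundary correctors in homogenization theory, arXiv:2610.17026.

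\bibitem{Pr} C. Prange, Asymptotic analysis of boundary layer correctors in periodic homogenization, \emph{SIAM J. Math. Anal.} 45 (2013); arXiv:1205.1472.

\bibitem{Sh} Z. Shen, \emph{Periodic Homogenization of Elliptic Systems}, Birkh\"auser, 2018.

\bibitem{SZ1} Z. Shen, J. Zhuge, Boundary layers in periodic homogenization of Neumann problems, \emph{Comm. Pure Appl. Math.} 71 (2018); arXiv:1610.05273.

\bibitem{SZ2} Z. Shen, J. Zhuge, Regularity of homogenized boundary data in periodic homogenization of elliptic systems, \emph{J. Eur. Math. Soc.} 22 (2020), 2751--2776.

\bibitem{Zh} J. Zhuge, Homogenization and boundary layers in domains of finite type, \emph{Comm. Partial Differential Equations} 43 (2018); arXiv:1612.05383.

\end{thebibliography}

\end{document}
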